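\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{stock}[thm]{Stock Examples}
\newtheorem*{stockend}{Examples 1.1.3, concluded}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathfrak X}
\newcommand{\g}{\mathfrak g}
\newcommand{\db}{\bar\partial}
\title{Positive formal neighborhoods and their convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32C22, 32G05, 14B20}

\begin{document}

\begin{abstract}
A formal neighborhood of a compact complex manifold $Y$ is called convergent if it comes from an actual embedding of $Y$ in a complex manifold. We prove that, in any codimension, every formal neighborhood with Griffiths positive normal bundle converges, provided $\dim Y\ge 2$. More generally, if the normal bundle has nondegenerate curvature of index $q$, then all its formal neighborhoods converge if and only if $q\neq 1$. In that case only finitely many of the obstructions to constructing an embedding order by order need to be checked.
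\end{abstract}

\maketitle

An embedding of a compact complex manifold $Y$ in a complex manifold $X$ has a formal completion, and two questions arise in comparing the one with the other. The first is whether the completion determines the germ of $X$ along $Y$. This is the \emph{formal principle}. For negative normal bundles it goes back to Grauert \cite{Gra}. For positive ones it was studied by Nirenberg--Spencer \cite{NS} and Griffiths \cite{Gri} and proved by Commichau--Grauert \cite{CG}; see \cite{Hi,Hw} for further cases. The second question is one of existence: given an abstract formal neighborhood of $Y$, is there any $X$ of which it is the completion? Our purpose is to answer the second question for positive normal bundles.

In two classical cases one obtains $X$ by algebraization. If $Y$ is projective with ample conormal bundle, the formal neighborhood contracts to an isolated singularity, to which the theorems of Artin and Elkik \cite{Ar,El} apply. If the normal bundle is an ample line bundle and $\dim Y\geq 2$, the multiples of the divisor $Y$ have enough sections to map the neighborhood to a projective variety (cf.\ \cite{Ha}). In higher codimension this route is closed, because a neighborhood with positive normal bundle may have no nonconstant meromorphic functions, as shown by Falla Luza, Loray and Pereira \cite{FLP}. We know of no earlier general existence theorem in that setting.

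We show that \emph{if $\dim Y\ge2$, every formal neighborhood of $Y$ with Griffiths positive normal bundle converges}. What matters is the signature of the curvature, and Theorem \ref{main} decides the question for every nondegenerate signature. It follows that embeddings with a given positive normal bundle are parametrized by an explicit affine algebraic set, and that they can be constructed from data of finite order.

The difficulty is the following. A formal neighborhood is described by a Kodaira--Spencer cochain $\sum\phi_k$, where $k$ is the order in the normal direction. Solving the $\db$-equation in order $k$ gains a factor $k^{-1/2}$, but the bracket contains the radial derivative and costs a factor $k$. So the usual majorant argument fails. We use the curvature to move the radial part of the cochain into its horizontal part. On horizontal cochains the bracket costs only $k^{1/2}$, and the majorant argument goes through. This device is adapted from Akahori's deformation theory of CR structures \cite{Ak}; the closing Remark gives more precise credits.

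In \S0 we prove the estimates we need, with constants independent of $k$. In \S1 we give definitions and examples and reduce to codimension one. In \S2 we put Kodaira--Spencer cochains in horizontal normal form. The main results are in \S3.

\section{Preliminaries}

\subsection{Weighted norms}
Let $P$ be a compact connected complex manifold of dimension $d$ with a Hermitian metric, and $L$ a Hermitian holomorphic line bundle on $P$. We write $\nabla$ for all connections induced by Chern connections. Let $F$ be a fixed Hermitian holomorphic bundle, possibly tensored with a bundle of tensors. For a smooth section $\alpha$ of $F\otimes L^k$, $k\ge1$, and an integer $s\geq 0$, set
\[
|\alpha|_s=\sum_{j=0}^s k^{(s-j)/2}|\nabla^j\alpha|,\qquad \|\alpha\|_s=\big\|\,|\alpha|_s\big\|_{L^2(P)} .
\]
Thus $k^{1/2}\|\alpha\|_s$ and $\|\nabla\alpha\|_s$ are at most $\|\alpha\|_{s+1}$. Throughout, $C$ denotes a constant that may depend on $s$ and $F$, but not on the powers of $L$ involved.

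\begin{lem}\label{norms}
(i) In smooth unitary local frames, the $C^m$ norm of the coefficients of $\alpha$ on a compact set is at most $C\|\alpha\|_{2(m+d+1)}$.

(ii) If $s\ge 4d+4$ and $\alpha,\beta$ are sections of $F\otimes L^k$ and $F'\otimes L^l$, then
\[\|\alpha\otimes\beta\|_s\le C\|\alpha\|_s\|\beta\|_s .\]
\end{lem}

\begin{proof}
In such frames an ordinary derivative differs from a covariant one by $A+kB$, with $A,B$ fixed smooth matrices. So the ordinary Sobolev norm of order $j$ is at most $C\|\alpha\|_{2j}$, and (i) is Sobolev's lemma. Applied to the $\nabla^j\alpha$, it gives $\sup|\alpha|_i\le C\|\alpha\|_{i+2d+2}$.

By the Leibniz rule and $(k+l)^{1/2}\le k^{1/2}+l^{1/2}$,
\[|\alpha\otimes\beta|_s\le C\sum_{i+j=s}|\alpha|_i|\beta|_j.\]
In each term one index is at most $s/2$. Estimate that factor in the sup norm and the other in $L^2$. Since $s/2+2d+2\le s$, this gives (ii).
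\end{proof}

\subsection{The basic estimate}
Let $\Theta$ be the curvature of $L$. We say that $L$ has \emph{index $q$} if the Hermitian form $\Theta(V,\bar V)$ on $T=T_P$ is everywhere nondegenerate, with exactly $q$ negative eigenvalues. Positive line bundles have index $0$. If $L$ has an index, the positive and negative eigenspaces form smooth subbundles of $T$. We may then choose the metric of $P$ so that all eigenvalues are $\pm1$, and we do so.

The following is a form of H\"ormander's estimate \cite{Ho}. We include the proof because uniformity in $k$ is essential.

\begin{prop}\label{basic}
Suppose $L$ has index $q\ne1$, and let $F$ be a Hermitian holomorphic bundle. There is a $k_0$ such that for all $k\ge k_0$, all $s\geq 0$ and all $\alpha\in A^{0,1}(F\otimes L^k)$,
\[\|\alpha\|_{s+1}\le C\big(\|\db\alpha\|_s+\|\db^*\alpha\|_s\big).\]
\end{prop}

\begin{proof}
Consider first $s=0$. Suppose $\alpha$ is supported in an open set with a unitary frame $V_a$ of $T$ such that $\Theta(V_a,\bar V_b)=\epsilon_a\delta_{ab}$, $\epsilon_a=\pm1$. Put $\alpha_b=\alpha(\bar V_b)$, and let $\nabla_a,\nabla_{\bar a}$ be the derivatives along $V_a,\bar V_a$. Write $\approx$ for equality up to an error bounded by $C\|\alpha\|(\|\nabla\alpha\|+\|\alpha\|)$, the norms being $L^2$ norms.

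Up to terms of order zero independent of $k$, the components of $\db\alpha$ are $\nabla_{\bar a}\alpha_b-\nabla_{\bar b}\alpha_a$, and $\db^*\alpha=-\sum\nabla_a\alpha_a$. Also $[\nabla_a,\nabla_{\bar b}]-k\epsilon_a\delta_{ab}$ is a first order expression in $\nabla$ with coefficients independent of $k$. Integration by parts therefore gives
\begin{gather}
Q:=\|\db\alpha\|^2+\|\db^*\alpha\|^2\approx\sum_{a,b}\|\nabla_{\bar a}\alpha_b\|^2+k\sum_b\epsilon_b\|\alpha_b\|^2,\notag\\
\|\nabla_a\alpha_b\|^2\approx\|\nabla_{\bar a}\alpha_b\|^2+k\epsilon_a\|\alpha_b\|^2.\label{swap}
\end{gather}
Using \eqref{swap} for the $q$ indices with $\epsilon_a=-1$, we get
\[
Q\approx\sum_b\Big(\sum_{\epsilon_a=1}\|\nabla_{\bar a}\alpha_b\|^2+\sum_{\epsilon_a=-1}\|\nabla_a\alpha_b\|^2+k(q+\epsilon_b)\|\alpha_b\|^2\Big).
\]
Since $q\ne1$, we have $q+\epsilon_b\ge1$ for all $b$. The derivatives missing from the right side are controlled by \eqref{swap}. Hence
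\[\|\nabla\alpha\|^2+k\|\alpha\|^2\le CQ+C\|\alpha\|(\|\nabla\alpha\|+\|\alpha\|).\]
A partition of unity extends this inequality to all $\alpha$. For large $k$ the last term is absorbed by the left side. This proves the case $s=0$ and fixes $k_0$.

Now put $D=\db+\db^*$ and assume $\|\alpha\|_s\le C\|D\alpha\|_{s-1}$ for all $\alpha$. Then
\begin{equation}\label{gain}k^{1/2}\|\alpha\|_s\le C\|D\alpha\|_s.\end{equation}
For a vector field $V$, the form $\nabla_V\alpha$ is again of type $(0,1)$, and
\[[D,\nabla_V]\alpha=A\nabla\alpha+(B+kB')\alpha\]
with fixed tensors $A,B,B'$. So
\[
\|\nabla_V\alpha\|_s\le C\|D\nabla_V\alpha\|_{s-1}\le C\big(\|D\alpha\|_s+k^{1/2}\|\alpha\|_s\big)\le C\|D\alpha\|_s .
\]
Let $V$ run through finitely many fields spanning each tangent space. Together with \eqref{gain}, this bounds $\|\alpha\|_{s+1}$.
\end{proof}

\section{Formal neighborhoods: basic notions}

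In \S1.1 we define formal neighborhoods and the index of a normal bundle, and list some examples to which we return at the end. In \S1.2 we blow up. This replaces the symmetric powers of the conormal bundle by the powers of a single line bundle, to which \S0 applies.

\subsection{Definitions and examples}
Let $Y$ be a compact connected complex manifold of dimension $n\geq 1$.

\begin{defn}
A \emph{formal neighborhood} $\X$ of $Y$, of codimension $r\geq 1$, is a sheaf of $\C$-algebras $\OO_\X$ on $Y$ with a surjection $\OO_\X\to\OO_Y$, locally isomorphic to $\OO_Y[[t_1,\dots,t_r]]\to\OO_Y$. If $I$ is the kernel, the \emph{normal bundle} is $N=(I/I^2)^*$.

We say that $\X$ \emph{converges} if it is isomorphic, compatibly with the maps to $\OO_Y$, to the completion along $Y$ of a complex manifold containing $Y$ as a submanifold. An \emph{infinitesimal neighborhood of order $m$} is defined like $\X$, with local model $\OO_Y[t]/(t)^{m+1}$.
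\end{defn}

Given a holomorphic vector bundle $N$ on $Y$, let $\pi:P\to Y$ be the bundle of lines in $N$, and $L=\OO_P(1)$ the dual of the tautological line bundle. Thus $\pi_*L^k=\operatorname{Sym}^kN^*$. If $r=1$, then $P=Y$ and $L=N^*$.

\begin{defn}
The bundle $N$ has \emph{index $q$} if $L$ admits a Hermitian metric of index $q$.
\end{defn}

\begin{stock}\label{stock}
{\bf A.} Suppose $N$ is \emph{Griffiths positive}: it has a Hermitian metric whose curvature satisfies $\langle\Theta_N(V,\bar V)v,v\rangle>0$ for all nonzero $V\in T_Y$ and $v\in N$. At a point $[v]\in P$, the curvature of the induced metric on $L$ is the orthogonal sum of the Fubini--Study form of the fibre and the form $-\langle\Theta_Nv,v\rangle/|v|^2$ on $T_Y$. So $N$ has index $n$. This applies to any quotient bundle of a direct sum of ample line bundles. Likewise, a Griffiths negative bundle has index $0$.

{\bf B.} (Cf.\ \cite{FLP}.) Let $Y\subset\PP^M$ with $M>2n$. A general holomorphic vector field $v$ on $\PP^M$ gives a nowhere zero section of $N_{Y/\PP^M}$. The formal functions along $Y$ annihilated by $v$ make up a formal neighborhood with normal bundle $N_{Y/\PP^M}/\OO_Yv$, which is Griffiths positive. By \cite{HM}, its meromorphic functions are rational first integrals of $v$. For very general $v$ these are constant.

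{\bf C.} Let $Y$ be a complex torus and $N$ a line bundle whose Hermitian form is nondegenerate with $q$ positive eigenvalues. Then $N$ has index $q$. Here $Y$ need not be algebraic.
\end{stock}

\subsection{Blowing up and down}
Put $S=\prod_{k\ge0}L^k$, a sheaf of filtered algebras on $P$. It is the completion of the total space of $L^{-1}$ along the zero section. Similarly $\pi_*S=\prod\operatorname{Sym}^kN^*$ is the completion of $N$ along $Y$.

Let $\mathfrak a_k$ be the sheaf on $P$ of holomorphic vector fields on $L^{-1}$ that are homogeneous of \emph{weight} $k$, meaning that they take $L^m$ to $L^{m+k}$. For $k\geq 1$ there is an exact sequence
\begin{equation}\label{atiyah}0\to L^k\to\mathfrak a_k\to T\otimes L^k\to0,\end{equation}
in which $L^k$ consists of the multiples of the Euler field. The sheaf of automorphisms of $S$ inducing the identity on the associated graded algebra is
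\[G=\exp\prod_{k\ge1}\mathfrak a_k.\]

A formal neighborhood $\X$ with normal bundle $N$ is glued from copies of $\pi_*S$ by automorphisms $g_{\alpha\beta}$ inducing the identity on the graded algebra. The logarithm of $g_{\alpha\beta}$ is a series of homogeneous vector fields of positive weight on $N$. Now $N$ and $L^{-1}$ agree off their zero sections, and a homogeneous field of positive weight extends across the zero section of $L^{-1}$. So the $g_{\alpha\beta}$ lift to a cocycle with values in $G$. This cocycle defines a formal neighborhood $\tilde\X$ of $P$ with conormal bundle $L$, and $\pi_*\OO_{\tilde\X}=\OO_\X$ as filtered algebras.

\begin{lem}\label{blow}
$\X$ converges if and only if $\tilde\X$ does.
\end{lem}

\begin{proof}
We may assume $r\geq 2$. If $\X$ is the completion of $X$, then $\tilde\X$ is the completion of the blowup of $X$ along $Y$.

Conversely, let $\tilde\X$ be the completion of $\tilde X\supset P$. The normal bundle $L^{-1}$ of $P$ restricts to $\OO(-1)$ on the fibres of $\pi$. By the theorem of Nakano and Fujiki \cite{FN}, this implies that $\tilde X$ is the blowup of a complex manifold $X$ along a submanifold $Y$, with $P\to Y$ as exceptional divisor. Let $I,J$ be the ideals of $Y,P$. The map
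\begin{equation}\label{push}\OO_X/I^{m+1}\to\pi_*(\OO_{\tilde X}/J^{m+1})\end{equation}
is bijective by induction on $m$, since $I^m/I^{m+1}=\pi_*L^m$. So the completion of $\OO_X$ is $\pi_*\OO_{\tilde\X}=\OO_\X$.
\end{proof}

\section{Horizontal Kodaira--Spencer theory}

In this section $P$ is any compact connected complex manifold and $L$ a Hermitian holomorphic line bundle on it. In \S2.1 we recall how formal neighborhoods of $P$ with conormal bundle $L$ correspond to solutions of the integrability equation. In \S2.2 we split the differential graded Lie algebra into horizontal and radial parts. The main point is Lemma \ref{key}, which removes the radial part without losing anything in the estimates.

\subsection{The Kodaira--Spencer cochain}
Set
\[\g^i_k=A^{0,i}(P,\mathfrak a_k),\qquad\g^i=\prod_{k\ge1}\g^i_k.\]
Elements of $\g^i$ act as derivations of degree $i$ on the algebra of smooth $(0,*)$-forms with values in $S$. The graded commutator and the differential $\delta=[\db,\ \cdot\ ]$ make $\g$ a differential graded Lie algebra.

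A cochain $\phi=\sum\phi_k\in\g^1$ is \emph{integrable} if $(\db+\phi)^2=0$, that is, if
\begin{equation}\label{MC}\delta\phi_k+\tfrac12\sum_{i+j=k}[\phi_i,\phi_j]=0\end{equation}
for all $k$. The gauge group $\exp\g^0$ acts by conjugating $\db+\phi$. For $a\in\g^0_k$, the element $\exp a$ replaces $\phi_k$ by $\phi_k-\delta a$ and leaves the terms of lower weight unchanged. Let $\OO_\phi$ be the sheaf of smooth sections of $S$ annihilated by $\db+\phi$.

The following passage between torsors and cochains is standard; see e.g.\ \cite[\S2.2]{Ra}.

\begin{lem}\label{KS}
The assignment $\phi\mapsto\OO_\phi$ is a bijection from gauge classes of integrable cochains to isomorphism classes of formal neighborhoods of $P$ whose conormal bundle is identified with $L$.
\end{lem}

\begin{proof}
Let a neighborhood be given by a cocycle $g_{\alpha\beta}$ in $G$ on a finite covering $(U_\alpha)$. Using a partition of unity, one weight at a time, we find $s_\alpha\in\exp\g^0(U_\alpha)$ with $s_\alpha g_{\alpha\beta}=s_\beta$. Since $g_{\alpha\beta}$ commutes with $\db$, the operators $s_\alpha\db s_\alpha^{-1}$ glue to an operator $\db+\phi$ of square zero. Its kernel over $U_\alpha$ is $s_\alpha(S)$, so $\OO_\phi$ is the given neighborhood.

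Conversely, let $\phi$ be integrable. On an open set where all $H^1(\mathfrak a_k)$ vanish, $\phi$ can be gauged to $0$ one weight at a time. So locally $\db+\phi=s_\alpha\db s_\alpha^{-1}$, and $\OO_\phi$ is a formal neighborhood.

Finally, an isomorphism $\OO_\phi\to\OO_{\phi'}$ is locally of the form $s'_\alpha h_\alpha s_\alpha^{-1}$ with $h_\alpha$ in $G$. A local gauge transformation is determined by its effect on holomorphic sections of $S$, hence also by its effect on $\OO_\phi$. So these expressions glue to an element of $\exp\g^0$ carrying $\phi$ to $\phi'$.
\end{proof}

The same construction applies modulo weights $>m$. A cocycle defined modulo those weights gives a cochain satisfying \eqref{MC} for $k\le m$. The corresponding neighborhood of order $m$ is the kernel of $\db+\phi$ on smooth sections of $S/\prod_{k>m}L^k$.

\subsection{The horizontal gauge}
Take local coordinates $z^a$ on $P$ and a holomorphic frame $e$ of $L$, and write $\partial\log|e|^2=\sum\theta_adz^a$. Let $Z_a$ act on the coefficients of an $L^m$-valued $(0,*)$-form as $\partial/\partial z^a+m\theta_a$. If $\zeta$ is the fibre coordinate on $L^{-1}$ defined by $e$, then
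\[Z_a=\partial/\partial z^a+\theta_a\zeta\,\partial/\partial\zeta,\]
the horizontal lift of $\partial/\partial z^a$ for the Chern connection.

These lifts give a global smooth splitting of \eqref{atiyah}. Accordingly we write an element of $\g^i_k$ as a pair
\[(\psi,u),\qquad\psi=\sum\psi^a\otimes\partial/\partial z^a\in A^{0,i}(T\otimes L^k),\quad u\in A^{0,i}(L^k).\]
It acts on an $L^m$-valued form $f$ by
\[f\mapsto\sum\psi^a\wedge Z_af+m\,u\wedge f.\]
We call the element \emph{horizontal} if $u=0$, and then identify it with $\psi$.

Since $[\db,Z_a]=m\,\db\theta_a\wedge$ on $L^m$-valued forms, we have
\begin{equation}\label{diff}\delta(\psi,u)=(\db\psi,\ \db u+c\psi),\qquad c\psi=\sum\db\theta_a\wedge\psi^a.\end{equation}
Here $c$ is contraction with the curvature $\Theta=\sum\db\theta_a\wedge dz^a$. It is given by a tensor independent of $k$. If $\Theta$ is nondegenerate, then
\[c:A^{0,0}(T\otimes L^k)\to A^{0,1}(L^k)\]
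is bijective, and its inverse is again given by a fixed tensor.

The $Z_a$ commute with one another, because $\partial\theta_a/\partial z^b$ is symmetric in $a,b$. So \emph{the bracket of horizontal elements is horizontal}. For elements of degree one it is
\[[\psi,\chi]^b=\sum_a\big(\psi^a\wedge Z_a\chi^b+\chi^a\wedge Z_a\psi^b\big).\]
The operator $Z_a$, applied to components, differs from the covariant derivative by terms of order zero independent of the weight. By Lemma \ref{norms}(ii), for horizontal $\psi\in\g^1_k$, $\chi\in\g^1_l$ and $s\ge4d+4$,
\begin{equation}\label{bracket}\|[\psi,\chi]\|_s\le C\|\psi\|_{s+1}\|\chi\|_{s+1}.\end{equation}

For the rest of \S2, assume that $L$ has index $q\ne1$. Fix $k_0\ge2$ such that Proposition \ref{basic} holds for $F=T$ and $F=\OO_P$. Let $B_k$ be the space of horizontal elements of $\delta\g^1_k$.

\begin{lem}\label{key}
(i) Every element of $\g^1_k$ is congruent modulo $\delta\g^0_k$ to a horizontal one.

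(ii) For $k\ge k_0$ we have $H^1(P,\mathfrak a_k)=0$, and there is a linear map $h_k$ from $B_k$ to the horizontal elements of $\g^1_k$ such that
\[\delta h_kR=R,\qquad\|h_kR\|_{s+1}\le C\|R\|_s .\]
\end{lem}

\begin{proof}
Part (i) follows from \eqref{diff}:
\begin{equation}\label{horiz}(\psi,u)-\delta(c^{-1}u,0)=(\psi-\db c^{-1}u,\ 0).\end{equation}

For (ii), suppose $\delta(\psi,u)=(R,0)$. By the Hodge decomposition, we may subtract an element $\delta(\xi,0)$ to arrange $\db^*\psi=0$. We may then subtract an element $\delta(0,f)=(0,\db f)$ to arrange $\db^*u=0$ as well. Now
\[\db\psi=R,\qquad\db u=-c\psi.\]
Applying Proposition \ref{basic} twice gives
\[\|\psi\|_{s+1}\le C\|R\|_s,\qquad\|u\|_{s+2}\le C\|\psi\|_{s+1}\le C\|R\|_s .\]
In particular $(\psi,u)$ vanishes if $R=0$, so $H^1(P,\mathfrak a_k)=0$. For the same reason $(\psi,u)$ is uniquely and linearly determined by $R$.

Put $h_kR=\psi-\db c^{-1}u$. By \eqref{horiz} we have $\delta h_kR=R$. The estimate follows from $\|\db c^{-1}u\|_{s+1}\le C\|u\|_{s+2}$.
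\end{proof}

For $k<k_0$, use (i) to choose any linear right inverse $h_k$ of $\delta$ on $B_k$ with horizontal values. For every $k$, extend $h_k$ linearly, in any way, to a map from all horizontal elements of $\g^2_k$ to horizontal elements of $\g^1_k$. Using (i) again, choose a space $H_k$ of horizontal cocycles mapping isomorphically onto $H^1(P,\mathfrak a_k)$. The sum
\[H=\bigoplus_{k\geq 1}H_k=\bigoplus_{k<k_0}H_k\]
is finite-dimensional. For $\eta=(\eta_k)\in H$, define a horizontal cochain $\phi(\eta)$ recursively by
\begin{equation}\label{rec}
R_k(\eta)=-\tfrac12\sum_{i+j=k}[\phi_i(\eta),\phi_j(\eta)],\qquad\phi_k(\eta)=\eta_k+h_kR_k(\eta).
\end{equation}
Then $\kappa_k(\eta)=\delta\phi_k(\eta)-R_k(\eta)$ is a vector-valued polynomial in $\eta$, homogeneous of weight $k$ when $\eta_j$ has weight $j$. So
\[K=\{\eta\in H:\kappa_k(\eta)=0\text{ for all }k\}\]
is a weighted homogeneous affine algebraic set. It consists of the $\eta$ for which $\phi(\eta)$ is integrable.

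\begin{prop}\label{normal}
Let $m\le\infty$, and suppose $\phi\in\g^1$ satisfies \eqref{MC} for $k\le m$. Then there is an $\eta\in H$ such that a gauge transform of $\phi$ agrees with $\phi(\eta)$ in weights $\le m$. Moreover $\kappa_k(\eta)=0$ for $k\le m$.
\end{prop}

\begin{proof}
The hypothesis is gauge invariant, and $\phi_j(\eta)$ depends only on $\eta_1,\dots,\eta_j$. Suppose that $k\le m$ and that $\phi_j=\phi_j(\eta)$ for $j<k$. By \eqref{MC}, $\delta\phi_k=R_k(\eta)$. This element is horizontal, so it lies in $B_k$. Hence $\phi_k-h_kR_k(\eta)$ is a cocycle, and equals $\eta_k+\delta a$ for some $\eta_k\in H_k$ and $a\in\g^0_k$. After applying $\exp a$ we have $\phi_k=\phi_k(\eta)$.

If $m=\infty$, the product of these gauge transformations is defined, since each weight is affected by finitely many of them. The last assertion is \eqref{MC} for the transformed cochain.
\end{proof}

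\section{Convergence}

We first show that the normal forms $\phi(\eta)$, $\eta\in K$, converge and define complex manifolds. We then show that in the excluded case of index one there are too many formal neighborhoods for all of them to converge. Both arguments are carried out for hypersurfaces in \S3.1. The results in arbitrary codimension are deduced in \S3.2.

\subsection{Case of hypersurfaces}

\begin{thm}\label{hyp}
Suppose $L$ has index $q\ne1$. For every $\eta\in K$, the formal neighborhood $\OO_{\phi(\eta)}$ converges. Consequently every formal neighborhood of $P$ with conormal bundle $L$ converges.
\end{thm}

\begin{proof}
The second assertion follows from the first by Lemma \ref{KS} and Proposition \ref{normal}. So let $\phi=\phi(\eta)$ with $\eta\in K$. Fix $m=2d+4$ and $s=2(m+d+1)$, and put $a_k=\|\phi_k\|_{s+1}$.

\emph{Step 1: growth.} Since $\eta\in K$, we have $R_k(\eta)=\delta\phi_k\in B_k$. For $k\ge k_0$ we have $\eta_k=0$. So \eqref{rec}, Lemma \ref{key}(ii) and \eqref{bracket} give
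\[a_k\le C_0\sum_{i+j=k}a_ia_j\qquad(k\ge k_0),\]
with $C_0$ independent of $k$. Put $\varepsilon=1/(16C_0)$, and choose $M>0$ so that
\begin{equation}\label{growth}a_k\le\varepsilon M^k/k^2\end{equation}
for $k<k_0$. Since $\sum_{i+j=k}(ij)^{-2}\le16/k^2$, induction gives \eqref{growth} for all $k$.

\emph{Step 2: the complex structure.} Regard sections of $L^k$ as functions on $L^{-1}$. By \eqref{growth} and Lemma \ref{norms}(i), the series $\sum\phi_k$ converges locally in $C^m$ on the disc bundle of radius $1/M$. Its sum has the form
\[\sum\phi^a_{\bar b}(z,\zeta)\,d\bar z^b\otimes Z_a,\]
with coefficients that are holomorphic in $\zeta$ and vanish at $\zeta=0$. The vector fields
\[\partial/\partial\bar\zeta,\qquad W_b=\partial/\partial\bar z^b+\sum_a\phi^a_{\bar b}Z_a\]
span a globally defined subbundle of the complexified tangent bundle. Along the zero section it is the usual bundle of $(0,1)$-vectors. So it defines an almost complex structure of class $C^m$ on a neighborhood $\tilde X$ of the zero section.

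The field $\partial/\partial\bar\zeta$ commutes with each $W_b$. The commutator $[W_b,W_c]$ is a combination of the $\partial/\partial z^a$ and $\partial/\partial\zeta$, with coefficients holomorphic in $\zeta$. The Taylor series in $\zeta$ of these coefficients are the components of $(\db+\phi)^2z^a$ and $(\db+\phi)^2e$, which vanish. So the structure is integrable. By the Newlander--Nirenberg theorem \cite{NN}, $\tilde X$ is a complex manifold, with holomorphic coordinates of class at least $C^1$. The zero section is a complex submanifold, and carries the original complex structure of $P$.

\emph{Step 3: the completion.} A local holomorphic function $f$ on $\tilde X$ is holomorphic in $\zeta$ and satisfies $W_bf=0$. Its Taylor coefficients along the fibres are therefore $C^1$ sections $f_k$ of $L^k$ with
\[\db f_k=-\sum_{i=1}^k\phi_i(f_{k-i}).\]
By induction and elliptic regularity they are smooth. Thus Taylor expansion is a homomorphism of filtered algebras $\OO_{\tilde X}|_P\to\OO_\phi$.

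It induces the identity on $\OO_P$. It takes a local equation of $P$ to a series with $f_0=0$ and $f_1$ nowhere zero. Hence it is an isomorphism on the associated graded algebras, and it identifies the completion of $\OO_{\tilde X}$ along $P$ with $\OO_\phi$.
\end{proof}

\begin{prop}\label{div}
If $L$ has index $1$, some formal neighborhood of $P$ with conormal bundle $L$ does not converge.
\end{prop}

\begin{proof}
For $L$ of index $q$ and any fixed holomorphic bundle $F$, the vanishing theorem of Andreotti--Grauert \cite{AG} and Serre duality give $H^i(P,F\otimes L^k)=0$ for $i\ne q$ and large $k$. Also $c_1(L)^d\neq0$, since $\Theta^d$ vanishes nowhere. By \eqref{atiyah} and Riemann--Roch, there is therefore a $k_1$ such that
\[H^0(\mathfrak a_k)=H^2(\mathfrak a_k)=0,\qquad H^1(\mathfrak a_k)\ne0\qquad(k\ge k_1).\]
Give each $\mathfrak a_k$ a Hermitian metric, and give $\g^1$ the product of the $C^\infty$ topologies. Call $\phi$ \emph{coclosed} if $\delta^*\phi_k=0$ for all $k$, and let $\mathcal H_k\subset\g^1_k$ be the space of harmonic forms.

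Every sequence in $\prod_{k\ge k_1}\mathcal H_k$ is the harmonic part of a coclosed integrable cochain vanishing in weights $<k_1$. Indeed, we can solve \eqref{MC} recursively: its quadratic term is closed by the Jacobi identity, and hence exact for $k\geq k_1$. By a diagonal argument, this infinite product of nonzero vector spaces is not a countable union of compact sets. So it suffices to show that the coclosed integrable $\phi$ with $\OO_\phi$ convergent lie in a countable union of compact subsets of $\g^1$.

Fix finite coverings $U''_\alpha\Subset U'_\alpha\Subset U_\alpha$ of $P$ by coordinate balls. In any complex manifold containing $P$ with conormal bundle $L$, the Stein submanifold $U_\alpha$ has a neighborhood biholomorphic to a neighborhood of the zero section of $L^{-1}|_{U_\alpha}$, by a map inducing the identity on $U_\alpha$ and on its normal bundle \cite{Si}. For some integer $\nu$, the resulting transition maps are defined on $|\zeta|<1/\nu$ over $U'_\alpha\cap U'_\beta$, with coordinates bounded by $\nu$. For fixed $\nu$, Cauchy's estimates and Montel's theorem show that the corresponding $G$-cocycles on $(U''_\alpha)$ form a relatively compact set. With a fixed partition of unity, the cochain constructed in Lemma \ref{KS} depends continuously on the cocycle. So every convergent neighborhood is represented by an element of a countable union $\Sigma$ of compact subsets of $\g^1$.

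It remains to account for gauge transformations. For $a\in\g^0$, the part of weight $k$ of $(\exp a)\cdot\phi$ is $\phi_k-\delta a_k$ plus a continuous function of the $\phi_j,a_j$ with $j<k$. The condition that it be coclosed determines $a_k$, continuously, once the harmonic part of $a_k$ is prescribed. These harmonic parts range over the finite-dimensional space $Z=\bigoplus_kH^0(\mathfrak a_k)$. Thus the coclosed cochains gauge equivalent to an element of $\Sigma$ form a continuous image of $Z\times\Sigma$, which is a countable union of compact sets. By Lemma \ref{KS} they include all those with $\OO_\phi$ convergent.
\end{proof}

\subsection{Arbitrary codimension}

\begin{thm}\label{main}
Let $Y$ be a compact connected complex manifold, and $N$ a holomorphic vector bundle on $Y$ of index $q$. Then all formal neighborhoods of $Y$ with normal bundle $N$ converge if and only if $q\ne1$.

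In particular, if $\dim Y\ge2$, every formal neighborhood of $Y$ with Griffiths positive normal bundle is the completion of a complex manifold along $Y$.
\end{thm}

\begin{proof}
Let $P,L$ be as in \S1.1. If $q\ne1$, apply Theorem \ref{hyp} and Lemma \ref{blow}. The last assertion then follows from Example A.

For the converse, we observe that every formal neighborhood $\OO_\phi$ of $P$ is of the form $\tilde\X$. Let $U\subset Y$ be a coordinate ball over which $N$ is trivial. On $\pi^{-1}U=U\times\PP^{r-1}$ we have
\[\mathfrak a_k\simeq\OO(k)^{\oplus n}\oplus\OO(k+1)^{\oplus r},\]
so $H^1(\pi^{-1}U,\mathfrak a_k)=0$ for all $k\ge1$. Hence $\phi$ is gauge trivial over $\pi^{-1}U$. It follows that $\pi_*\OO_\phi$ is a formal neighborhood $\X$ of $Y$ with $\OO_{\tilde\X}=\OO_\phi$. If $q=1$, Proposition \ref{div} and Lemma \ref{blow} now give an $\X$ that does not converge.
\end{proof}

\begin{cor}\label{finite}
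Suppose $N$ has index $q\ne1$.

(i) Each point $\eta$ of the affine algebraic set $K$ defines an embedding $Y\subset X_\eta$ with normal bundle $N$. Every formal neighborhood with normal bundle $N$ is the completion of some $X_\eta$.

(ii) There is an $m_0$ with the following property. If $m\ge m_0$, an infinitesimal neighborhood of $Y$ of order $m$ with normal bundle $N$ comes from an embedding of $Y$ in a complex manifold if and only if it extends to order $m+1$.
\end{cor}

\begin{proof}
Let $X_\eta$ be the blowdown of the manifold constructed in Theorem \ref{hyp}. Then (i) follows from Proposition \ref{normal} and the proof of Lemma \ref{blow}.

For (ii), the Hilbert basis theorem gives an $m_0$ such that $K$ is defined by the equations $\kappa_k=0$, $k\le m_0$. Suppose we are given a neighborhood of order $m+1$, with $m\ge m_0$. Its transition maps specify the base and fibre coordinates up to degree $m+1$ in $t$. So their logarithms are determined in weights $\le m$, and lifting to $P$ gives a $G$-cocycle modulo weights $>m$.

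Let $\phi$ be the associated cochain, as in the paragraph after Lemma \ref{KS}. By Proposition \ref{normal}, we may assume that $\phi$ agrees with $\phi(\eta)$ in weights $\le m$, where $\kappa_k(\eta)=0$ for $k\leq m$. Then $\eta\in K$. By \eqref{push}, the neighborhood of order $m$ of $Y$ in $X_\eta$ is the truncation of the given one. The converse is clear.
\end{proof}

\begin{stockend}
{\bf A.} Let $N$ be Griffiths positive and $n\ge2$. By \cite{CG}, two germs of embeddings of $Y$ with normal bundle $N$ are biholomorphic as soon as their completions are isomorphic. Together with Theorem \ref{main}, this shows that completion is a \emph{bijection} from isomorphism classes of germs to isomorphism classes of formal neighborhoods, and that every germ is one of the $X_\eta$.

When $n=2$, the obstruction space $H^2(P,\mathfrak a_k)$ is nonzero for all large $k$. Corollary \ref{finite} shows that nevertheless only finitely many obstructions matter. When $n=1$, divergent neighborhoods always exist.

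{\bf B.} These neighborhoods are convergent but not algebraizable. So the manifold in Theorem \ref{main} cannot in general be taken algebraic, even when $Y$ is projective.

{\bf C.} Tori of every dimension carry line bundles of index one, and hence divergent formal neighborhoods. The exception in Theorem \ref{main} is thus a matter of signature and is not confined to curves.
\end{stockend}

\begin{rem}
Several ingredients above come from earlier work. On the unit circle bundle of $L^{-1}$, the norms of \S0.1 are those of Folland--Stein \cite{FS}, taken one Fourier mode at a time. The idea of avoiding a loss of derivatives by restricting to deformations tangent to the contact distribution is Akahori's \cite{Ak}, who used it to construct versal families of strongly pseudoconvex CR structures; see also \cite{AGL}. Horizontal deformation tensors that are holomorphic along discs appear in the work of Bland--Duchamp \cite{BD} on convex domains. The majorant \eqref{growth} is that of Kodaira and Spencer (see \cite{Ko}).

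We have not settled the convergence question for normal bundles that are merely ample in the sense of \cite{Ha}. Ampleness gives the vanishing of $H^1(P,\mathfrak a_k)$ for large $k$ when $n\geq 2$, but our proof also uses a metric with nondegenerate curvature, both for the estimate of \S0.2 and to invert $c$. Nor do we decide whether positive neighborhoods are algebraizable when $\dim Y$ exceeds the codimension, the range that the examples of \cite{FLP} leave open.
\end{rem}

\end{document}
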